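\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,left=1.8cm,right=1.8cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathsf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\Eu}{\mathsf{Eu}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Znr}{\mathbb Z_p^{\mathrm{nr}}}

\title{Shokurov's conic-bundle conjecture in every dimension}
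\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an extremal conic bundle over a smooth complex projective variety $S$ of any dimension is irrational if $2K_S+\Delta$ is pseudoeffective, where $\Delta$ is the discriminant. In fact, the total space is not ruled unless the bundle has a rational section. This extends the theorem of Cavenaghi--Katzarkov--Pomerleano--Zhang on threefolds. Pseudoeffectivity produces a flat endomorphism of rank one of the quantum connection, and quantum $K$-theory at roots of unity shows that this is incompatible with a ruling.
\end{abstract}
\maketitle

\section{Introduction}

The rationality of a conic bundle is constrained by the size of its discriminant. We work over $\C$, and a \emph{conic bundle} is a flat morphism $\pi:X\to S$ of smooth projective varieties whose fibers are plane conics. Thus $X\subset\PP(\mathcal E)$ is the zero locus of a quadratic form $\operatorname{Sym}^2\mathcal E\to\mathcal L$ on a bundle of rank three, and the \emph{discriminant} $\Delta$ is the divisor of its determinant. The conic bundle is \emph{extremal} if $\rho(X)=\rho(S)+1$, and \emph{standard} if, in addition, $\Delta$ has normal crossings. Put
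\[
m:=\dim S\geq1,\qquad \Delta_S:=2K_S+\Delta .
\]

Shokurov conjectured that a standard conic bundle over a rational surface is irrational when $|\Delta_S|\neq\emptyset$; see \cite[Conjecture~10.3]{Shokurov} and the survey \cite{Prokhorov}. Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} proved this with the theory of atoms \cite{KKPY,Cai}. In higher dimension, Sarkisov's theorem \cite{Sarkisov} applies to standard conic bundles under the stronger condition $|4K_S+\Delta|\neq\emptyset$, and degeneration methods apply to very general members of certain families \cite{AO}. We prove the statement in every dimension, under a numerical hypothesis, and with a stronger conclusion. A variety is \emph{ruled} if it is birational to some $Y\times\PP^1$.

\begin{maintheorem}\label{thm:A}
Let $\pi:X\to S$ be an extremal conic bundle over a smooth projective variety. If $\Delta_S$ is pseudoeffective, then $X$ is irrational. Moreover, $X$ is ruled only if $\pi$ has a rational section, and in that case $\Delta=0$ and $S$ is not uniruled.
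\end{maintheorem}

No generality is assumed, and there is no condition on the singularities of $\Delta$ beyond the smoothness of $X$. We make no claim about stable rationality.

\subsection{The quantum calculation}

The proof in \cite{CKPZ} uses low dimension twice. It contracts curves on $S$ until $\Delta_S$ is nef, and it uses the atoms of points and curves, which are the only possible centers of blowups. In general we have neither a smooth model with nef adjoint class nor a description of the atoms of the centers. Two results replace these steps.

As in \cite{CKPZ}, we start from the vertical quantum product, which counts only the curves contracted in $S$. We call a local factor of this algebra a \emph{simple block} if the class of a fiber acts on it with rank one. That operator extends uniquely to a flat endomorphism of the full quantum connection, possibly with poles in the loop variable $z$. The block is \emph{regular} if no pole appears. Precise definitions are in Section~\ref{sec:blocks}.

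\begin{maintheorem}\label{thm:B}
Let $\pi:X\to S$ be an extremal conic bundle. If $S$ is uniruled and $\Delta_S$ is pseudoeffective, then $\pi$ has a regular simple block.
\end{maintheorem}

To prove this, we examine the first curve class $\beta$ at which a pole appears. A weight argument, modeled on the one in \cite{CKPZ}, gives $\Delta_S\cdot\beta<0$. The degeneration formula, used as in \cite{MP,HLR}, gives $D\cdot\beta\geq0$ for every effective divisor $D$. No minimal model is needed.

\begin{maintheorem}\label{thm:C}
Let $f:X\to S$ be a morphism of smooth projective varieties with $\dim X=\dim S+1$. If $f$ has a regular simple block, then $X$ is not birational to $Y\times\PP^1$ for any uniruled variety $Y$.
\end{maintheorem}

The proof is arithmetic. The theorem of Givental and Tonita \cite{GT,GiX} yields, for each large prime $p$, a quantum version $\Sigma$ of the Adams operation $\psi^p$. The operation $\psi^p$ multiplies the point class of a $d$-fold by $p^d$. We show that a regular simple block gives an element on which $\Sigma$ is divisible by $p^m$, whereas a center of dimension $d$ accounts for at most $p^d$.

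For quiver varieties and other quasimap targets, such operations and their relation to difference equations at roots of unity are due to Koroteev--Smirnov \cite{KS} and Bai--Lee \cite{BL}. The idea of constraining a connection through $p$-curvature goes back to Katz \cite{Katz}. It was applied to quantum connections by Chen \cite{Chen} and Pomerleano--Seidel \cite{PS}.

\subsection{Birational consequences}

Every fibration in rational curves is birational to a standard conic bundle \cite{Sarkisov}. Theorem~\ref{thm:A} therefore restricts all such fibrations on projective space.

\begin{maincorollary}\label{cor:D}
Let $\pi:X\to S$ be a standard conic bundle with $X$ rational. Then a minimal model program for $(S,\frac12\Delta)$ ends with a Mori fiber space. If $S=\PP^m$, then $\deg\Delta\leq2m+1$.
\end{maincorollary}

\subsection{Organization of the paper}

Section~\ref{sec:quantum} defines simple blocks and studies them under blowups. Section~\ref{sec:conic} proves Theorem~\ref{thm:B}. Section~\ref{sec:K} constructs $\Sigma$ and estimates its divisibility. Section~\ref{sec:birational} proves Theorems~\ref{thm:C} and~\ref{thm:A} and the corollary.

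\section{Basics of quantum cohomology}\label{sec:quantum}

\subsection{The quantum connection}

Let $V$ be a smooth projective variety and $\HH(V):=H^{\mathrm{even}}(V,\C)$. We write $|\alpha|$ for half the real degree of a class, and $\HH^j$ for the classes with $|\alpha|=j$. Curve classes are taken in $H_2(V,\Q)$. Choose a homogeneous basis $(\gamma_i)$ of $\HH(V)$, and put
\[
t:=\sum_{|\gamma_i|\geq2}t_i\gamma_i,\qquad \deg t_i:=1-|\gamma_i|,\qquad \deg Q^B:=c_1(V)\cdot B,\qquad \deg z:=1 .
\]
Let $\Lambda$ be the ring of finite sums of homogeneous series $\sum_BQ^Bg_B(t)$, indexed by effective classes. Each $g_B$ is a polynomial. The big quantum product $\star$ has coefficients in $\Lambda$.

Define derivations $\partial_\alpha$, linear in $\alpha$, as follows: $\partial_{\mathbf1}=0$; for $D\in\HH^1$, the derivation $\partial_D$ multiplies $Q^Bg_B$ by $D\cdot B$; and $\partial_{\gamma_i}=\partial/\partial t_i$ for $|\gamma_i|\geq2$. The operators
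\[
\nabla_\alpha:=z\partial_\alpha+\alpha\star
\]
commute for constant $\alpha$. An endomorphism is \emph{flat} if it commutes with all of them. If $\Eu:=c_1(V)+\sum(1-|\gamma_i|)t_i\gamma_i$, then $\partial_{\Eu}$ is the grading of $\Lambda$. The descendant fundamental solution $L$ satisfies
\[
L\nabla_\alpha=(z\partial_\alpha+\alpha^{\leq1}\smile)L,\qquad L(-z)^*L(z)=1,
\]
where $\alpha^{\leq1}$ is the component in $\HH^0\oplus\HH^1$, and the adjoint is taken for the Poincar\'e pairing.

A \emph{change of parameters} consists of a ring $\Lambda'$ of Novikov series, a monomial substitution for the $Q^B$, and a class $\tau\in\HH(V)\otimes\Lambda'$. It induces the map $\tau^*$ with $Q^B\mapsto Q^Be^{\tau\cdot B}$ and $t_i\mapsto\tau_i$. Since the $g_B$ are polynomials, $\tau$ may have a constant term in $\HH^{\geq2}$. The pulled-back connection attaches to a derivation $\delta$ of $\Lambda'$ the operator $z\delta+(\delta\tau+\delta\log Q)\star$. Its fundamental solution is $L(\tau):=e^{\tau^{\leq1}/z}\tau^*L$.

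\subsection{Vertical coefficients}

Let $f:V\to S$ be a morphism to a smooth projective variety of dimension $m$. Fix an ample divisor $H$ on $S$. We omit $f^*$ from the notation.

For a series $g$, let $g_\beta$ be the sum of its terms with $f_*B=\beta$. We call $g_0$ its \emph{vertical part}, and $H\cdot\beta$ the \emph{$H$-degree} of $g_\beta$. Let $\Bbbk$ be an algebraic closure of the field of quotients $g/g'$, where $g$ and $g'$ lie in the same $\Lambda_\beta$. Then $\widehat\Lambda:=\prod_\beta\Bbbk\Lambda_\beta$ is a complete local domain with residue field $\Bbbk$. The derivations $\partial_\alpha$ extend to it, and $\partial_H$ kills $\Bbbk$.

The \emph{vertical algebra} is $(\HH(V)\otimes\Bbbk,\star_0)$. Classes from $S$ act on it by cup product. It is a Frobenius algebra, so each local factor has a one-dimensional socle. We call the local factors \emph{blocks} and identify them with their idempotents.

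A change of parameters compatible with the classes on $S$ is \emph{faithful} if $(\tau^*g)_\beta\neq0$ for all nonzero $g\in\Lambda_\beta$. This holds if $\tau$, reduced modulo the Novikov variables, is a formal submersion onto $\HH(V)$. To see this, take the terms of least ample degree and use the linear independence of exponentials over polynomials. It also holds if the monomials are unchanged and this reduction equals $t$. By Hensel's lemma, a faithful change extends to an injection $\widehat\Lambda\to\widehat{\Lambda'}$ compatible with derivations.

\subsection{Simple blocks}\label{sec:blocks}

We use the standard formal splitting lemma, for differential and for difference operators.

\begin{lemma}\label{lem:projector}
Let $\mathcal R$ be a commutative ring. Let $\mathbf D$ be an operator on $\mathcal R[[w]]^N$ of the form $w\partial+A$ or $A\sigma$. Here $A$ is a matrix, $\partial$ is a derivation of $\mathcal R$, and $\sigma$ is an automorphism that fixes $w$ and is the identity modulo $w$. Let $\epsilon$ be an idempotent commuting with $A(0)$. Assume that the characteristic polynomials of $A(0)$ on its image and kernel have invertible resultant. Then $\epsilon$ lifts uniquely to an idempotent $\Pi$ commuting with $\mathbf D$. This lift commutes with every operator of either form that commutes with $\mathbf D$.
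\end{lemma}
\begin{proof}
The map $[A(0),-]$ is bijective on off-diagonal matrices. Existence and uniqueness follow order by order in $w$. If $\mathbf D'$ commutes with $\mathbf D$, the leading coefficient of $(1-\Pi)\mathbf D'\Pi$ is a linear map intertwining the two blocks of $A(0)$, so it vanishes. The same holds for $\Pi\mathbf D'(1-\Pi)$.
\end{proof}

Apply the lemma to the vertical part of $\nabla_\alpha$ for general $\alpha$. Each block $\epsilon$ lifts to an idempotent $\Pi$ over $\Bbbk[[z]]$ that is flat for the vertical connection. By uniqueness, $\Pi$ is homogeneous and $\Pi(-z)^*=\Pi(z)$.

The block is \emph{simple} if $H^m$ acts on it with rank one. In this case $P_0:=H^m\Pi$ has rank one. For $\beta\neq0$, the operator $z(H\cdot\beta)+[H,-]$ is invertible over Laurent series in $z$. Hence there is a unique endomorphism
\[
P=\sum_\beta P_\beta
\]
that commutes with $\nabla_H$, has vertical part $P_0$, and has Laurent series in $z$ as coefficients. Explicitly, $P=M^{-1}P_0M$, where $M:=L_0^{-1}L$ intertwines the full and the vertical connections. The equation for $M$ in the direction $H$ shows that each $M_\beta$ is polynomial in $z^{-1}$. Thus $P$ is flat of rank one.

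We call $\epsilon$ \emph{regular} if no $P_\beta$ has a pole at $z=0$. Otherwise, its \emph{obstruction classes} are the classes $\beta$ of least $H$-degree for which $P_\beta$ has a pole.

Let $\lambda_0$ be the covector with the same kernel as $P_0$ and with $\lambda_0(\mathbf1)=1$. Modulo $z$, it is the character $\chi$ of the block. Put
\[
G:=\lambda_0(M\mathbf1),\qquad\lambda:=G^{-1}\lambda_0M .
\]

\begin{lemma}\label{lem:riccati}
The obstruction classes are also the classes of least $H$-degree at which $\lambda$ has a pole, or at which $\log G$ has a pole of order at least two. For such a class $\beta$, let $\varphi z^{-k-1}$, with $k\geq1$, be the most singular term of $(\log G)_\beta$. Then $\partial_{\Eu}\varphi=(k+1)\varphi$, and
\begin{equation}\label{eq:derivation}
\partial_{\alpha\star_0\gamma}\varphi=\chi(\alpha)\,\partial_\gamma\varphi+\chi(\gamma)\,\partial_\alpha\varphi .
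\end{equation}
\end{lemma}
\begin{proof}
The kernels of $\lambda_0$ and $\lambda$ are stable under the vertical and the full connection, respectively. Therefore
\begin{equation}\label{eq:riccati}
\lambda(\alpha)=\lambda_0(\alpha)+z\partial_\alpha\log G,\qquad
\lambda(\alpha\star\gamma)=z\partial_\alpha\lambda(\gamma)+\lambda(\alpha)\lambda(\gamma).
\end{equation}
Since $\partial_H$ multiplies terms of class $\beta$ by $H\cdot\beta$, the first identity shows that $\lambda_\beta$ has a pole exactly when $(\log G)_\beta$ has one of order at least two.

Unitarity of $M$ and self-adjointness of $P_0$ give $P=c\,G(z)G(-z)\,\lambda(-z)^\vee\otimes\lambda(z)$, where $c$ is a unit of $\Bbbk[[z]]$. Simple poles of $\log G$ cancel in $G(z)G(-z)$. So $P$ has no pole up to a given class if $\lambda$ has none. The converse follows from $P\alpha=\lambda(\alpha)P\mathbf1$.

The coefficient of $z^{-k}$ in the class-$\beta$ part of the second identity is \eqref{eq:derivation}. Finally, $G$ is homogeneous of degree zero.
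\end{proof}

\begin{lemma}\label{lem:uniruled}
If $S$ is uniruled, the unique block of the identity $S\to S$ is not regular.
\end{lemma}
\begin{proof}
Here $G=1+z^{-2}\sum\frac{Q^B}{N!}\langle\mathrm{pt},t,\ldots,t\rangle_{0,N+1,B}+O(z^{-3})$. By Koll\'ar and Ruan \cite[Theorem~4.2.10]{Kollar}, \cite{Ruan}, some invariant $\langle\mathrm{pt},H^2,\ldots,H^2\rangle_B$ with $B\neq0$ is nonzero. Apply Lemma~\ref{lem:riccati}.
\end{proof}

\subsection{Blowups and projective bundles}

We need the following decomposition theorems, restricted to even cohomology; see \cite{IritaniNotes} for parity.

\begin{theorem}[{\cite[Theorem~1.1]{Iritani}, \cite[Theorem~5.1]{IK}}]\label{thm:iritani}
Let $\widetilde V\to V$ be the blowup of a smooth connected center $Z$ of codimension $r\geq2$, or a $\PP^{r-1}$-bundle associated with a vector bundle. Let the list $(V_j)$ consist of $V$ and $r-1$ copies of $Z$ in the first case, and of $r$ copies of $V$ in the second. Consider the graded ring $\Lambda'=\C[\mathfrak q^{\pm1/\nu}][[Q,\tilde\tau]]$, for a suitable $\nu$, where $Q$ denotes the Novikov variables of $V$. There is a formally invertible change of variables $\tilde\tau\mapsto(\tau_j)$ over $\Lambda'$, and an isomorphism $\Psi$ over $\Lambda'[[z]]$ from the quantum connection of $\widetilde V$ at $\tilde\tau$ to the direct sum of those of the $V_j$ at $\tau_j$. The Novikov monomial of a curve is replaced by that of its image in $V$, times a power of $\mathfrak q$.
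\end{theorem}

\begin{proposition}\label{prop:invariance}
Suppose that $V$ maps to $S$. After extension of the coefficient fields, the vertical algebra of $\widetilde V$ is the product of those of the $V_j$, compatibly with multiplication by $H$. The resulting bijection of simple blocks preserves regularity and obstruction classes. A center that does not dominate $S$ has no simple block.
\end{proposition}
\begin{proof}
All the changes of parameters are faithful. The vertical part $\Psi_0$, at $z=0$, identifies the algebras of multiplication operators. It commutes with $H$, which is how $\nabla_H$ acts on vertical coefficients. By Lemma~\ref{lem:projector}, $\Psi_0$ intertwines the idempotents $\Pi$. By uniqueness of the extension from $P_0$, the map $\Psi$ intertwines the pulled-back endomorphisms $P$. Neither a faithful change nor conjugation by $\Psi$ alters the first classes at which a pole occurs. The last assertion holds because $H^m=0$ on such a center.
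\end{proof}

\section{Quantum cohomology of conic bundles}\label{sec:conic}

In this section we prove Theorem~\ref{thm:B}. Let $\pi:X\to S$ be an extremal conic bundle. Since $R\pi_*\cO_X=\cO_S$, extremality gives $b_2(X)=b_2(S)+1$.

\subsection{Stabilization and classical cohomology}

The vertical product becomes simpler after adding hyperbolic planes to the quadratic form; compare \cite{Kuznetsov}. Put $\mathcal E_1:=\mathcal E$, and let $\mathsf q_1$ be the equation of $X$. For odd $e$, define
\[
\mathcal E_{e+2}:=\mathcal E_e\oplus\cO\oplus\mathcal L,\qquad \mathsf q_{e+2}(x,v,w):=\mathsf q_e(x)+vw .
\]
The quadric bundle $X_e:=\{\mathsf q_e=0\}\subset\PP(\mathcal E_e)$ has relative dimension $e$, and its total space is smooth by the Jacobian criterion. Projection from the section $x=v=0$ gives
\begin{equation}\label{eq:link}
\Bl_SX_{e+2}\simeq\Bl_{X_e}\PP(\mathcal E_e\oplus\cO).
\end{equation}

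Let $b_V(T):=\sum_j\dim\HH^j(V)\,T^j$. By \eqref{eq:link} and induction,
\begin{equation}\label{eq:betti}
b_{X_e}-(1+T+\cdots+T^e)\,b_S=T^{(e-1)/2}\bigl(b_X-(1+T)b_S\bigr).
\end{equation}
By extremality and Poincar\'e duality, $b_X-(1+T)b_S$ involves only the degrees $2,\ldots,m-1$.

Fix $e:=2m+1$, and write $f:X_e\to S$ and $i:X_e\hookrightarrow\PP(\mathcal E_e)$. Put
\[
h:=c_1(\cO(1))+\tfrac12c_1(\mathcal L),\qquad C:=-\tfrac12\Delta_S .
\]
Then $[X_e]=2h$. Since $[\Delta]=(e+2)c_1(\mathcal L)-2c_1(\mathcal E_e)$, adjunction gives
\begin{equation}\label{eq:c1}
c_1(X_e)=eh+C .
\end{equation}
Chern classes of degree greater than $m$ vanish on $S$. Hence the relation satisfied by $h$ on $\PP(\mathcal E_e)$ has the form $h^2u(h)=0$, where $u\in\HH(S)[x]$ is monic of degree $e$ and $u(0)=0$. Write $\Res$ for the coefficient of $x^{-1}$ in an expansion at infinity. For a polynomial $g$,
\begin{equation}\label{eq:push}
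f_*g(h)=2\Res\frac{g(x)}{x\,u(x)} .
\end{equation}
We abbreviate $u(h)$ to $u$. In particular $f_*1=0$, $f_*u=2$ and $f_*u^2=0$.

The pairing on $\HH^{\mathrm{amb}}:=\bigoplus_{j=0}^eh^j\HH(S)$ is nondegenerate. Let $\HH^\perp$ be its orthogonal complement. By \eqref{eq:betti}, a nonzero homogeneous class $\theta\in\HH^\perp$ satisfies
\begin{equation}\label{eq:range}
\tfrac{e+3}2\leq|\theta|\leq\tfrac{e-3}2+m .
\end{equation}
Since $i_*(hu)=0$, the class $hu$ lies in $\HH^\perp$, and it vanishes by \eqref{eq:range}. Thus $\HH^{\mathrm{amb}}$ is the image of $i^*$, and $i_*\HH^\perp=0$. It follows that $2h\theta=i^*i_*\theta=0$ for $\theta\in\HH^\perp$.

\subsection{The vertical quantum product}

The vertical curve classes of $X_e$ are the multiples of the class of a line. Let $q_f$ be its Novikov monomial, of degree $e$. Write $\deg$ for the operator that multiplies $\HH^j$ by $j$, extended linearly over the coefficients.

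\begin{lemma}\label{lem:vertical}
Set $t=0$ and invert $q_f$. The kernel of $h\star_0$ is
\[
\mathsf N:=(u-2q_f)\HH(S)\oplus\HH^\perp,
\]
and $h\star_0$ is invertible on its orthogonal complement. The projection onto $\mathsf N$ is multiplication by the idempotent $\epsilon_\circ:=(2q_f-u)/4q_f$. For homogeneous $a\in\HH(S)$ and $\theta\in\HH^\perp$,
\[
\epsilon_\circ\star_0\deg(\epsilon_\circ a)=\bigl(\tfrac e2+|a|\bigr)\epsilon_\circ a,\qquad \epsilon_\circ\star_0\deg(\theta)=|\theta|\,\theta .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:range}, the quantum corrections to $h\star_0\theta$ have negative degree, so $h\star_0\theta=0$. For the same reason, only lines contribute to $h\star_0u$, and their contribution lies in $\HH^1\subset\HH^{\mathrm{amb}}$.

The virtual class of vertical lines is $4x_1x_2(x_1+x_2)$ on $\operatorname{Gr}(2,\mathcal E_e)$. Here $x_1,x_2$ are the Chern roots of the dual tautological bundle, shifted by $\frac12c_1(\mathcal L)$. An insertion $g(h)$ contributes $(g(x_1)-g(x_2))/(x_1-x_2)$. By the Gysin formula for Grassmann bundles, the two-point invariant of $u$ and $g(h)$, pushed forward to $S$, is
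\[
-2\Res_{x_1,x_2}\frac{(u(x_1)-u(x_2))(g(x_1)-g(x_2))(x_1+x_2)}{x_1x_2\,u(x_1)u(x_2)}
=-4\Res_{x_1,x_2}\frac{(g(x_1)-g(x_2))(x_1+x_2)}{x_1x_2\,u(x_2)} .
\]
Taking the residue in $x_1$ gives $4\Res g/u$, which is $2f_*(hg(h))$ by \eqref{eq:push}. Hence $h\star_0u=2q_fh$, and $\mathsf N$ lies in the kernel.

Modulo the nilpotent ideal $\HH^{>0}(S)$, the operator $h\star_0$ on $\HH^{\mathrm{amb}}$ is that of a smooth quadric. Its characteristic polynomial there is $x^{e+1}-4q_fx$. So $\mathsf N$ is the whole generalized kernel, and self-adjointness gives the orthogonal decomposition. Finally,
\[
f_*(u-2q_f)=2,\qquad f_*\bigl(u(u-2q_f)\bigr)=-4q_f,\qquad f_*\bigl((u-2q_f)^2\bigr)=-8q_f .
\]
Thus $\mathbf1$ projects to $\epsilon_\circ$, and $ua$ projects to $\frac12(u-2q_f)a$. The formulas follow.
\end{proof}

Let $V$ be $X_e$, or a variety obtained from it by blowups whose centers do not dominate $S$. Let $F$ be a general fiber, which is a smooth quadric. Restriction $\HH(V)\to\HH(F)$ is surjective, and its kernel is the annihilator of $H^m$. It carries $\star_0$ and $L_0$ to the product and the fundamental solution $L_F$ of $F$ at $t|_F$.

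The quantum cohomology of $F$ is semisimple at $t=0$, so the simple blocks of $V$ correspond to its $e+1$ characters. For each of them, $\lambda_0$ factors through $\HH(F)$. By Lemma~\ref{lem:projector}, its coefficients in $z$ are homogeneous elements of $\C[q_f^{\pm1/e}][[t|_F]]$. Consequently, in Lemma~\ref{lem:riccati},
\begin{equation}\label{eq:denominators}
\varphi\in\Lambda_\beta[q_f^{\pm1/e}].
\end{equation}
The \emph{special block} of $X_e$ is the simple block with $\chi(h)|_{t=0}=0$.

\subsection{Weights of obstruction classes}

\begin{proposition}\label{prop:weight}
Every obstruction class $\beta$ of the special block satisfies $\Delta_S\cdot\beta<0$.
\end{proposition}
\begin{proof}
Lift $\epsilon_\circ$ to an idempotent $\epsilon$ for $\star_0$ over $\C[q_f^{\pm1}][[t]]$. Then $\chi(\epsilon)=1$. By \eqref{eq:derivation}, $\partial_\epsilon\varphi=0$ and $\partial_{\epsilon\star_0\alpha}\varphi=\partial_\alpha\varphi$ for all $\alpha$. Put $\xi:=\epsilon\star_0(\Eu-C)$. Then
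\begin{equation}\label{eq:eigen}
\partial_\xi\varphi=(k+1-C\cdot\beta)\,\varphi .
\end{equation}
By \eqref{eq:c1} and Lemma~\ref{lem:vertical}, $\xi$ vanishes at $t=0$. We compute its linear part.

The four-point function is symmetric, and $\partial_C$ kills vertical coefficients. Homogeneity therefore gives, for $|\gamma_i|\geq2$ and homogeneous $\gamma$,
\[
\partial_{\gamma_i}\bigl((\Eu-C)\star_0\gamma\bigr)
=(1-|\gamma_i|)\,\gamma_i\star_0\gamma+\partial_{\Eu}(\gamma_i\star_0\gamma)
=(1+|\gamma|-\deg)(\gamma_i\star_0\gamma).
\]
Apply this to the homogeneous components of $\epsilon_\circ$, and project onto $\mathsf N$. The term involving the derivative of $\epsilon$ disappears, because $\epsilon_\circ\star_0h=0$. Since $\xi=\epsilon\star_0\xi$, the linear part of $\xi$ is $\Theta(t)$, where
\[
\Theta(\alpha):=\bigl(1+\tfrac e2-\epsilon_\circ\star_0\deg\bigr)(\epsilon_\circ\star_0\alpha).
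\]
By Lemma~\ref{lem:vertical}, $\Theta$ kills the orthogonal complement of $\mathsf N$. It has eigenvalue $1-|a|$ on $\epsilon_\circ a$. By \eqref{eq:range}, its eigenvalues on $\HH^\perp$ are at most $-\frac12$. The only positive eigenvalue is thus the one on $\epsilon_\circ$.

Subtract from $\xi$ a linear function of $t$ times $\epsilon$, so as to replace this eigenvalue by zero. Equation \eqref{eq:eigen} is unchanged. The new operator $\Theta'$ has nonpositive eigenvalues and kills $\HH^0\oplus\HH^1$.

By \eqref{eq:denominators}, $\varphi$ is a nonzero power series in $t$. The divisor components of $\xi$ vanish at $t=0$, so they raise the order in $t$. On the term of lowest order, $\partial_\xi$ therefore acts as the linear vector field induced by $\Theta'$ on $\HH(X_e)/(\HH^0\oplus\HH^1)$. Its eigenvalues on polynomials are nonpositive. Hence $C\cdot\beta\geq k+1>0$.
\end{proof}

\subsection{Obstruction classes are movable}

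For a descendant parameter $\mathbf t(\psi)$, consider Givental's function
\[
\mathcal J(\mathbf t):=\mathbf1+\frac{\mathbf t(-z)}z+\frac1z\sum_{B,N,i}\frac{Q^B}{N!}
\Bigl\langle\frac{\gamma_i}{z-\psi},\mathbf t(\psi),\ldots,\mathbf t(\psi)\Bigr\rangle_{0,N+1,B}\gamma^i .
\]
If $\mathbf t\equiv t$ modulo $Q$, it can be written uniquely as
\begin{equation}\label{eq:cone}
\mathcal J(\mathbf t)=L(\tau)\,\mathbf c(z),\qquad\tau\equiv t,\quad\mathbf c\equiv\mathbf1\pmod Q,
\end{equation}
where $\mathbf c$ has no negative powers of $z$ \cite{GiF}. Keep $V$ and $F$ as above.

\begin{lemma}\label{lem:slice}
Let $j:D\hookrightarrow V$ be a smooth prime divisor that does not dominate $S$. There is a parameter $\mathbf t=t+j_*\mathbf s(\psi)$, homogeneous of degree one, with $\mathbf s\equiv0$ modulo $Q$, such that $\mathcal J(\mathbf t)|_F$ involves only classes $B$ with $D\cdot B\geq0$.
\end{lemma}
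\begin{proof}
Degenerate $V$ to $V\cup_D\PP_D$, where $\PP_D:=\PP(N_{D/V}\oplus\cO)$. Lift $j_*\mathbf s$ to the strict transform of $D\times\mathbb A^1$, so that it specializes to the section at infinity of $\PP_D$. Lift all other insertions by pullback from $V$.

The class $\mathcal J(\mathbf t)|_F$ is determined by the invariants whose first insertion is divisible by $H^m$. Such an insertion vanishes on $\PP_D$. The degeneration formula \cite{Li} thus expresses these invariants as sums over trees rooted at a vertex mapping to $V$.

Sum over all subtrees that can be attached to the root along one edge. This gives a class $y_\mu(Q,t,\mathbf s)\in\HH(D)$ for each contact order $\mu\geq1$; we record curve classes by their images in $V$. Our series becomes the generating series of relative invariants of $(V,D)$, with interior insertions $t$ and relative insertions $y=(y_\mu)$. The class $B$ of the root satisfies $D\cdot B\geq0$, since this number is the sum of its contact orders. It suffices to make $y$ independent of $Q$.

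A subtree of class zero is a single vertex mapping to a fiber of $\PP_D\to D$. At $Q=t=0$, the linear part of $y$ in $\mathbf s$ sends $\alpha\psi^a$ to
\[
\bigl(c_{a,\mu}\,c_1(N_{D/V})^{a+1-\mu}\alpha\bigr)_{1\leq\mu\leq a+1},\qquad c_{a,\mu}\in\Q .
\]
The coefficient $c_{\mu-1,\mu}$ is nonzero, because the invariant $\langle\mathrm{pt}\,\psi^{\mu-1}\mid\mu\rangle$ of $\PP^1$ relative to a point equals $1/\mu!$; compare \cite{MP}. So the linear part is a bijection $\HH(D)[\psi]\to\bigoplus_\mu\HH(D)$.

We can therefore solve $y(Q,t,\mathbf s)=y(0,t,0)$ uniquely, order by order in $Q$ and $t$. The solution is homogeneous and vanishes at $Q=0$.
\end{proof}

\begin{proposition}\label{prop:movable}
Let $\beta$ be an obstruction class of a simple block of $X_e$. Then $D'\cdot\beta\geq0$ for every effective divisor $D'$ on $S$.
\end{proposition}
\begin{proof}
Choose a sequence of blowups $V\to X_e$, with smooth centers over $D'$, such that all components of the pullback of $D'$ are smooth. By Proposition~\ref{prop:invariance}, $\beta$ is an obstruction class of a simple block of $V$. We now work on $V$.

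By \eqref{eq:denominators}, $\varphi$ has a term of least degree for a fixed ample class on $V$. Let $B\in H_2(V,\Q)$ be its exponent, so that $f_*B=\beta$. It suffices to show that $D\cdot B\geq0$ for every component $D$ of the pullback of $D'$.

Take $\mathbf t$ from Lemma~\ref{lem:slice}, and $\tau,\mathbf c$ from \eqref{eq:cone}. A vertical curve meeting $F$ is disjoint from $D$. Hence the vertical part of $\mathcal J(\mathbf t)|_F$ is $L_F\mathbf1$. Uniqueness in \eqref{eq:cone}, applied to $F$, gives $\tau_0|_F=t|_F$ and $\mathbf c_0|_F=\mathbf1$. In particular, $\tau_0^*\lambda_0=\lambda_0$. Put
\[
M':=L_0(\tau_0)^{-1}L(\tau),\qquad G':=\lambda_0(M'\mathbf c)=\lambda_0\bigl(L_F^{-1}\mathcal J(\mathbf t)|_F\bigr).
\]
The only Novikov monomials in $\lambda_0$ and $L_F$ are powers of $q_f$, and $D$ has degree zero on $F$. Thus $G'$ and $\log G'$ involve only classes of nonnegative $D$-degree.

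Uniqueness of the extension from $P_0$ gives $\tau^*P=M'^{-1}(\tau_0^*P_0)M'$. Hence $\lambda_0M'=G''\,\tau^*\lambda$, where $G'':=\lambda_0(M'\mathbf1)$. As in \eqref{eq:riccati},
\[
z\partial_H\log G''=(\tau^*\lambda)(H+\partial_H\tau),\qquad \log G'=\log G''+\log\bigl((\tau^*\lambda)(\mathbf c)\bigr).
\]
The class $\partial_H\tau$ has no vertical part, and $\lambda$ has no pole in $H$-degree less than $H\cdot\beta$. It follows that $(\log G'')_\beta$ has most singular term $(\tau_0^*\varphi)z^{-k-1}$. The last logarithm has a pole of order at most $k$ in class $\beta$.

Therefore $\tau_0^*\varphi$ involves only classes of nonnegative $D$-degree. Since $\tau_0\equiv t$ modulo $Q$, it has the same terms of least ample degree as $\varphi$. So $D\cdot B\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

If the special block had an obstruction class $\beta$, Proposition~\ref{prop:movable} and pseudoeffectivity would give $\Delta_S\cdot\beta\geq0$. This contradicts Proposition~\ref{prop:weight}. Hence $X_{2m+1}$ has a regular simple block.

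By Lemma~\ref{lem:uniruled} and Proposition~\ref{prop:invariance}, a projective bundle over $S$ has no regular simple block. Apply Proposition~\ref{prop:invariance} to both sides of \eqref{eq:link}. If $X_{e+2}$ has a regular simple block, then so does $X_e$. Descending induction reaches $X_1=X$.\qed

\section{Quantum $K$-theory at roots of unity}\label{sec:K}

\subsection{Shift operators}

Let $W$ be a smooth projective variety. Choose topological vector bundles $\mathcal V_i$ forming a basis of $K^0(W)\otimes\Q$. Invert an integer $N$ so that they form a basis of $K:=K^0(W)[1/N]$ on which the Euler pairing is perfect. Let $(\mathcal V^i)$ be the dual basis. Put
\[
R:=\Z[1/N][[Q,y]],\qquad\mathbf y:=\sum y_i\mathcal V_i,
\]
where the Adams operations act by $Q^B\mapsto Q^{\ell B}$ and $y_i\mapsto y_i^\ell$. The fundamental solution of permutation-equivariant quantum $K$-theory is
\[
T(q)\,\alpha:=\alpha+\sum_{B,n,i}Q^B\Bigl\langle\frac{\mathcal V_i}{1-q\mathbb L},\alpha,\mathbf y,\ldots,\mathbf y\Bigr\rangle^{S_n}_{0,n+2,B}\mathcal V^i .
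\]
Here $\mathbb L$ is the cotangent line at the first marking, and the correlator is the $S_n$-invariant part of a virtual Euler characteristic.

The coefficients of $T$ are rational functions of $q$ with poles only at roots of unity \cite[Section~1]{GiX}. Their Taylor coefficients at $q=0$ are integral. For topological insertions, this is seen by first pushing forward to $W^{n+2}$ and then applying the equivariant Gysin map. Thus the coefficients lie in $\Z[1/N][q,(1-q^j)^{-1}:j\geq1]$.

Let $\Fr_\ell$ act on matrix entries by $(q,Q,y)\mapsto(q^{\ell^2},Q^\ell,y^\ell)$. Expansions in $q$ are taken separately for each monomial in $Q$ and $y$.

\begin{theorem}[Givental--Tonita, Givental]\label{thm:adelic}\leavevmode
\begin{enumerate}
\item[(i)] Set $q=e^{-z}$ and identify $K\otimes\C$ with $\HH(W)$ by the Chern character. Then
\[
T=\triangle\,L(\tau)\,U,
\]
where $U$ is an invertible power series in $z$, and $\triangle$ is multiplication by a series independent of $Q,y$. The parameter $\tau\in\HH(W)[[Q,y]]$ has constant term in $\HH^{\geq2}$, and its linear part in $y$ at $Q=0$ is $\operatorname{ch}\mathbf y$.
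\item[(ii)] Let $\zeta$ be a root of unity of order $\ell>1$. Near $q=\zeta$,
\[
T\,\Phi=\triangle_\zeta\,\psi^\ell\,\Fr_\ell(T),
\]
where $\Phi$ is an invertible power series in $q-\zeta$ over $\Q(\zeta)[[Q,y]]$. Here $\psi^\ell$ is the Adams operation on $K$, and $\triangle_\zeta$ is multiplication by an invertible power series independent of $Q,y$.
\end{enumerate}
\end{theorem}

This is the adelic characterization \cite{GT}, \cite[Theorem~1]{GiX}, written for tangent spaces. In the notation of \cite{GiX}, the columns of $T$ are the derivatives of $\mathbf f_1$ with respect to $\mathbf t_1$, at $\mathbf t_1=\mathbf t_2=\cdots=\mathbf y$. By condition (i) there, they form a basis of a tangent space to the fake cone. That cone is $\triangle$ times the cohomological cone \cite[Section~3]{Tonita}, which gives our first formula.

The linear space in condition (ii) of \cite{GiX} does not depend on $\mathbf t_1$, so it contains the columns of $T$. This gives the second formula. The exponent $\ell^2$ combines the substitution $q^{1/\ell}$ in that condition with the Adams operation on $q$.

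Consider the commuting operators $\cO(-D)q^{\partial_D}$, for divisors $D$, and $q^{y_i\partial_{y_i}}$. For a product $\mathbf S$ of such operators, define the \emph{shift operator}
\[
\bA:=T^{-1}\mathbf ST=A(q)\,\sigma,
\]
where $\sigma$ rescales the variables by powers of $q$. We write $\bA_D$ and $\bA_i$ for the generators, and $\bA^\ell=A^{(\ell)}\sigma^\ell$.

Part (i) gives $T^{-1}\mathbf S^cT=U^{-1}\exp(-c\nabla)U$ for all $c\in\Q$, where $\nabla$ is the corresponding operator of the pulled-back connection. This has no pole at $q=1$. Near $\zeta$, we have $\mathbf S\psi^\ell\Fr_\ell=\psi^\ell\Fr_\ell\mathbf S^{1/\ell}$. So part (ii) shows that $A$ has no pole at $\zeta$, and that
\begin{equation}\label{eq:intertwine}
\bA^\ell\,\Phi=\Phi\,\Fr_\ell(A)\,\sigma^\ell .
\end{equation}
It follows that $A$ has entries in $\Z[1/N][q^{\pm1}][[Q,y]]$.

The matrices $b_i:=(1-A_i(1))/y_i$ have entries in $R$, and they reduce to multiplication by $\mathcal V_i$ at $Q=y=0$. After conjugation by $U|_{z=0}$, they form a basis of the algebra of quantum multiplications at $\tau$. Applying their products to $\mathbf1$ shows that the structure constants lie in $R$. Thus
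\[
\cA:=\bigoplus_iRb_i
\]
is a commutative algebra, and $K\otimes R$ is a free $\cA$-module of rank one.

The change of parameters $\tau$ is faithful. For any $f:W\to S$, the blocks of the vertical part of $\cA$ therefore correspond to the blocks of Section~\ref{sec:quantum}. The vertical part of $T$ commutes with line bundles from $S$, so the vertical part of $A_H$ is $\cO(-H)$.

\subsection{The quantum Adams operation}

Let $\Gamma$ be the lattice of exponents of the monomials $x^\gamma$ in $Q$ and $y$. Order it lexicographically: first by the degrees with respect to a chosen list of nef divisors, then by an ample degree, then by total degree in $y$, breaking ties lexicographically. Then $R$ embeds in a ring of Hahn series. Put
\[
\KK:=\bigcup_{\mathcal R,\nu}\mathcal R((x^{\Gamma/\nu})),
\]
where $\mathcal R$ runs over the finitely generated subrings of $\overline\Q$, and $\nu\geq1$. This is a henselian valued field with residue field $\overline\Q$ and divisible value group. Hence it is algebraically closed.

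Any finite set of elements of $\KK$ lies in $\Znr((x^{\Gamma/\nu}))$ for all large primes $p$, after fixing an embedding $\overline\Q\subset\overline\Q_p$. We may also assume that its nonzero elements are units there. The $p$-adic completion $\mathfrak o$ of this ring is a discrete valuation ring with uniformizer $p$. For $\ell=p^k$, extend $\Fr_\ell$ to it by the $k$th power of Frobenius on $\Znr$. Let $v_p$ be the valuation with $v_p(p)=1$; for a matrix, take the minimum over its entries.

Let $\zeta$ have order $p$. For $a\in\cA\otimes\Znr((x^{\Gamma/\nu}))$, define
\[
\Sigma(a):=\Phi(\zeta)\,\Fr_p(a)\,\Phi(\zeta)^{-1}.
\]
This is a $\Fr_p$-semilinear ring homomorphism. By \eqref{eq:intertwine},
\[
\Sigma(b_i)=\bigl(1-A_i^{(p)}(\zeta)\bigr)/y_i^p ,
\]
which has entries in $R[\zeta]$. This formula has three consequences:
\begin{itemize}
\item $\Sigma(a)$ has integral entries, and $\Sigma$ extends to $\cA\otimes\mathfrak o$;
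\item $\Sigma(a)\equiv a^p$ modulo $1-\zeta$;
\item $\Sigma(a)$ commutes with all shift operators at $q=\zeta$.
\end{itemize}

Now fix $f:W\to S$ and $H$, and put $\eta:=1-\cO(-H)$. Assume that an initial segment of our list of nef divisors vanishes on exactly the vertical effective classes. The \emph{initial part} of $a\in\cA\otimes\KK$ is its part of least degree for this segment, divided by a monomial. It is an element of the vertical algebra.

\begin{lemma}\label{lem:upper}
Suppose that the initial part of $a$ is a nonzero multiple of $\eta^d\epsilon$, where $\epsilon$ is a block with $\eta^{d+1}\epsilon=0$. Then $v_p(\Sigma(a))\leq d$ for all large $p$.
\end{lemma}
\begin{proof}
Let $\Sigma_0$ be the vertical part of $\Sigma$. By \eqref{eq:intertwine}, $\Sigma_0(\eta)=1-\cO(-pH)=\eta\,(p+\cdots)$, where the omitted terms are divisible by $\eta$. The second factor is invertible over $\Q$. Hence $\eta^{d+1}\Sigma_0(\epsilon)=0$, and
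\begin{equation}\label{eq:adams}
\Sigma_0(\eta^d\epsilon)=p^d\,\eta^d\,\Sigma_0(\epsilon).
\end{equation}
Moreover $\eta^d\Sigma_0(\epsilon)\equiv\eta^d\epsilon\not\equiv0$ modulo $1-\zeta$, for large $p$. The initial part of $\Sigma(a)$ is \eqref{eq:adams} times a unit, so it has valuation $d$.
\end{proof}

\subsection{Regularity and divisibility}

\begin{proposition}\label{prop:divisibility}
Assume that the order on $\Gamma$ begins with the $H$-degree, and take initial parts for this degree. Let $\epsilon$ be a simple block of $f:W\to S$.
\begin{enumerate}
\item[(i)] If $\epsilon$ is regular, some $a\in\cA\otimes\KK$ spans a one-dimensional ideal and satisfies $v_p(\Sigma(a))\geq m$ for all large $p$.
\item[(ii)] If $\epsilon$ is not regular, and the initial part of $a$ is a nonzero multiple of $\eta^m\epsilon$, then $v_p(\Sigma(a))<m$ for all large $p$.
\end{enumerate}
\end{proposition}
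\begin{proof}
We first construct $P$ in $K$-theory. The eigenvalues of the matrices $A_i(1)=1-y_ib_i$ are principal units, and these form a torsion-free group. So some product $\bA$ of the $\bA_i$ has the property that the vertical part of $A(1)$ separates the blocks. Choose $\mathcal R$ and $\nu$, with $1/\nu\in\mathcal R$, so that $\mathcal R((x^{\Gamma/\nu}))$ contains these eigenvalues and the inverses of their differences.

Lemma~\ref{lem:projector} lifts $\epsilon$ to an idempotent $\Pi$ over $\mathcal R((x^{\Gamma/\nu}))[[q-1]]$ that commutes with the vertical shift operators. Let $P=\sum_jP_j$ be the unique extension of $P_0:=\eta^m\Pi$ commuting with $\bA_H$, where $j$ is the $H$-degree. It is determined by a recursion of the form
\begin{equation}\label{eq:recursion}
q^j\,\cO(-H)\,P_j-P_j\,\cO(-H)=(\text{terms involving }P_i\text{ with }i<j).
\end{equation}
Thus $P_j$ is a power series in $q-1$ over $\mathcal R((x^{\Gamma/\nu}))$, divided by a product of powers of the $1-q^i$ with $i\leq j$.

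By Theorem~\ref{thm:adelic}(i), the last assertion of Lemma~\ref{lem:projector}, and uniqueness of extensions, $UPU^{-1}$ is the pullback of the endomorphism of Section~\ref{sec:blocks}. So $P$ has rank one and commutes with all shift operators. It has no pole at $q=1$ exactly when $\epsilon$ is regular.

\medskip
Let $p$ be large, and let $\zeta$ have order $\ell=p^k$, with $k\geq1$. Since $\zeta-1$ is topologically nilpotent, $\Pi$ has a Taylor expansion at $\zeta$ over $\mathfrak o[\zeta]$. We claim that
\begin{equation}\label{eq:frobproj}
\Phi_0\,\Fr_\ell(\Pi)\,\Phi_0^{-1}=\Pi\qquad\text{near }q=\zeta .
\end{equation}
In this paragraph all operators are vertical. Both sides commute with $\bA^\ell$, by \eqref{eq:intertwine}, and $\sigma^\ell$ is the identity at $q=\zeta$. Let $\kappa$ be the eigenvalue of $A(1)$ on $\epsilon$. The matrix $A^{(\ell)}(\zeta)$ is conjugate to $\Fr_\ell(A(1))$, so the differences of its distinct eigenvalues are units. At $q=\zeta$, the left side of \eqref{eq:frobproj} is its spectral idempotent for $\Fr_\ell(\kappa)$. This idempotent is integral. It is congruent to $\epsilon$ modulo $1-\zeta$, because $A^{(\ell)}(\zeta)\equiv A(1)^\ell$ and $\Fr_\ell(\kappa)\equiv\kappa^\ell$. The idempotent $\Pi(\zeta)$ commutes with it and has the same reduction, so they are equal. Lemma~\ref{lem:projector} lifts this idempotent over $\Znr[\zeta]((x^{\Gamma/\nu}))[[q-\zeta]]$, and by uniqueness both sides of \eqref{eq:frobproj} equal that lift.

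Since $\dim S=m$, we have $\Phi_0\eta^m\Phi_0^{-1}=(1-\cO(-\ell H))^m=\ell^m\eta^m$. An endomorphism commuting with $\bA_H^\ell$ is determined, over Laurent series in $q-\zeta$, by its vertical part. Hence
\begin{equation}\label{eq:frobP}
\Phi\,\Fr_\ell(P)\,\Phi^{-1}=\ell^m P\qquad\text{near }q=\zeta .
\end{equation}

\medskip
(i) Suppose that $P$ has no pole at $q=1$. By \eqref{eq:frobP}, it has no pole at any root of unity of $p$-power order. In $\mathfrak o[[q-1]]$, each $1-q^i$ is a unit times a product of cyclotomic polynomials of $p$-power order. Weierstrass division now shows that every $P_j$ has entries in $\mathfrak o[[q-1]]$.

The matrix $P(1)$ commutes with $\cA$, so it belongs to $\cA$ after extension of scalars. It has rank one, so it spans a one-dimensional ideal. Evaluating \eqref{eq:frobP} at a root of order $p$ gives
\[
\Sigma(P(1))=p^mP(\zeta)\equiv0\pmod{p^m}.
\]
The ideal is the socle of a local factor and does not depend on $p$. It therefore has a generator $a$ over the algebraically closed field $\KK$. For large $p$, the vertical part $\eta^m\epsilon$ of $P(1)$ is nonzero modulo $p$. Hence $a\in\mathfrak o\,P(1)$, and (i) follows.

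\medskip
(ii) Rescale $a$ so that it equals $\eta^m\epsilon$ plus terms of positive $H$-degree, and enlarge $\mathcal R$ and $\nu$ to accommodate $a$. Let $j_0$ be least such that $P_{j_0}$ has a pole at $q=1$. Take $p>\nu j_0$ so large that the leading polar coefficient is nonzero modulo $p$. For $\zeta$ of order $p$, the values $P_j(\zeta)$ with $j\leq j_0$ are defined, and $P_{j_0}(\zeta)$ is not integral.

By \eqref{eq:adams} and \eqref{eq:frobproj}, the matrix $p^{-m}\Sigma(a)$ has vertical part $P_0(\zeta)$. It commutes with $\bA_H$ at $q=\zeta$, so it satisfies \eqref{eq:recursion} there. That recursion has a unique solution in degrees $j\leq j_0$, because $\zeta^j\neq1$ for $0<j\leq j_0$ in $\frac1\nu\Z$. Hence the part of degree $j_0$ of $p^{-m}\Sigma(a)$ is $P_{j_0}(\zeta)$, which is not integral.
\end{proof}

\section{Birational reduction and nonruledness}\label{sec:birational}

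\subsection{Towers of blowups}

Let $Y$ be a smooth projective variety of dimension $m$, and consider
\begin{equation}\label{eq:tower}
W=Y_r\longrightarrow\cdots\longrightarrow Y_1\longrightarrow Y_0=Y\times\PP^1\longrightarrow Y_{-1}=Y,
\end{equation}
where $Y_{k+1}\to Y_k$, for $k\geq0$, blows up a smooth connected center $Z_k$ of dimension less than $m$. Choose ample divisors $H_k$ on $Y_k$. Define $\KK$ using the list $H_{-1},H_0,\ldots,H_r$.

\begin{proposition}\label{prop:tower}
Assume that $Y$ is uniruled. If $a\in\cA\otimes\KK$ spans a one-dimensional ideal, then $v_p(\Sigma(a))<m$ for all large $p$.
\end{proposition}
\begin{proof}
The initial part of $a$ for the segment $H_{-1},\ldots,H_k$ spans a one-dimensional ideal of the vertical algebra of $W\to Y_k$. It thus spans the socle of a block $\epsilon_k$. The character of $\epsilon_k$ specializes to that of $\epsilon_{k+1}$.

Call a block over $Y_k$ \emph{principal} if $H_k^{m+1}$ acts nontrivially on it. For $k\geq0$ there is exactly one, since this operator has rank one. The block $\epsilon_r$ is principal, and $\epsilon_{-1}$ is not. Choose $k$ such that $\epsilon_{k+1}$ is principal and $\epsilon_k$ is not.

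We determine the block $\epsilon_k$. For $V=Y_j$ with $j\geq k+1$, take the ring $\widehat\Lambda$ of $V\to Y_{k+1}$, and set to zero all classes that are not contracted in $Y_k$. Over the resulting complete local domain, the principal block over $Y_{k+1}$ lifts to a direct factor $\mathcal B(V)$ of the quantum algebra. The class $H_k$ acts on it by cup product. For $V=W$, the block $\epsilon_k$ is a local factor of its geometric generic fiber, because its character specializes to the principal one.

Apply Theorem~\ref{thm:iritani} to $Y_{j+1}\to Y_j$. The factors coming from $Z_j$ are killed by $H_{k+1}^{m+1}$ in the vertical algebra over $Y_{k+1}$. Hence $\mathcal B(Y_{j+1})$ and $\mathcal B(Y_j)$ become isomorphic after injective changes of coefficients, compatibly with $H_k$. So their geometric generic fibers have the same local factors.

Finally, $\mathcal B(Y_{k+1})$ is the entire vertical algebra of $Y_{k+1}\to Y_k$. By Proposition~\ref{prop:invariance}, its blocks are $\HH(Y_k)$ and copies of $\HH(Z_k)$ if $k\geq0$, and two copies of $\HH(Y)$ if $k=-1$. In each case $H_k$ acts by cup product.

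If $k\geq0$, then $\epsilon_k$ is a copy of $\HH(Z_k)$, because it is not principal. Its socle is spanned by $(1-\cO(-H_k))^d\epsilon_k$, where $d=\dim Z_k<m$. Lemma~\ref{lem:upper} applies.

If $k=-1$, then $\epsilon_k$ is a simple block of $W\to Y$, and its socle is spanned by $(1-\cO(-H_{-1}))^m\epsilon_k$. By Proposition~\ref{prop:invariance} and Lemma~\ref{lem:uniruled}, it is not regular. Proposition~\ref{prop:divisibility}(ii) applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

Suppose that $X$ is birational to $Y\times\PP^1$, with $Y$ smooth, projective and uniruled. Elimination of indeterminacy gives a tower \eqref{eq:tower} with a birational morphism $W\to X$. By weak factorization \cite{AKMW}, $W$ and $X$ are connected by blowups and blowdowns of smooth projective varieties over $X$. The centers have dimension less than $m=\dim S$. By Proposition~\ref{prop:invariance}, $W\to S$ has a regular simple block.

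We now have two fields containing $R$. Let $\KK_1$ be defined by an order beginning with $H$, and let $\KK_2$ be the field of Proposition~\ref{prop:tower}. Proposition~\ref{prop:divisibility}(i) gives a one-dimensional ideal of $\cA\otimes\KK_1$.

Choose $b\in\cA$ separating the characters of $\cA\otimes\KK_1$. Let $\theta_1$ be its eigenvalue on this ideal, and let $g$ be the minimal polynomial of $\theta_1$ over $\operatorname{Frac}R$. The ideal is the socle of the generalized eigenspace of $\theta_1$. So it is spanned by $a(\theta_1)$ for some polynomial $a$ with coefficients in $\cA$. For every root $\theta$ of $g$ in $\KK_2$, the element $a(\theta)$ also spans a one-dimensional ideal. Thus, for all large $p$,
\begin{equation}\label{eq:conflict}
v_p\bigl(\Sigma(a(\theta_1))\bigr)\geq m,\qquad v_p\bigl(\Sigma(a(\theta))\bigr)<m\quad\text{for every root }\theta\in\KK_2\text{ of }g .
\end{equation}

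Let $\mathfrak o_1$ and $\mathfrak o_2$ be the corresponding complete discrete valuation rings. Both contain the completion $\mathfrak o_0$ of $R_{(p)}$, compatibly with $v_p$ and $\Fr_p$. A nonzero element of $R$ is divisible by only finitely many primes not dividing $N$. So, for large $p$, the polynomial $g$ has coefficients in $\mathfrak o_0$ and invertible discriminant, and it splits in $\mathfrak o_2$.

Choose a root $\theta_2\in\mathfrak o_2$ of the minimal polynomial of $\theta_1$ over $\mathfrak o_0$. Then $\mathfrak o_0[\theta_1]\simeq\mathfrak o_0[\theta_2]$ as unramified extensions of $\mathfrak o_0$. This isomorphism preserves $v_p$. It also preserves $\Fr_p$, because a Frobenius lift extends uniquely to an \'etale extension.

The matrices $\Sigma(b_i)$ have entries in $R[\zeta]$, so they are the same on both sides. Hence $\Sigma(a(\theta_1))$ and $\Sigma(a(\theta_2))$ have the same valuation. This contradicts \eqref{eq:conflict}.\qed

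\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:D}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $X$ is birational to $Y\times\PP^1$. By Theorems~\ref{thm:B} and~\ref{thm:C}, at least one of $S$ and $Y$ is not uniruled. The fibration over that base contracts every rational curve through a very general point. Hence the two fibrations have the same general fibers.

It follows that $S$ is birational to $Y$, that it is not uniruled, and that $\pi$ has a rational section. In particular, $X$ is not rational.

Finally, the closure of a rational section is a divisor of degree one on the fibers. If $\Delta\neq0$, extremality makes a fiber numerically equivalent to twice a line in a singular fiber. Every divisor would then have even degree on the fibers. Thus $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Theorem~\ref{thm:A}, $K_S+\frac12\Delta$ is not pseudoeffective. For $S=\PP^m$ this says that $\deg\Delta\leq2m+1$. The pair $(S,\frac12\Delta)$ is klt, because $\Delta$ has normal crossings. The first assertion follows from \cite[Corollary~1.3.3]{BCHM}.
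\end{proof}

\end{document}
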